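\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ca}{\mathcal A}
\newcommand{\cd}{\mathcal D}
\newcommand{\cg}{\mathcal G}
\newcommand{\ck}{\mathcal K}
\newcommand{\cp}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bk}{\mathbf k}
\newcommand{\bff}{\mathbf f}
\newcommand{\bO}{\boldsymbol\Omega}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nn}{\mathsf n}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
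\newtheorem{remark}[theorem]{Remark}

\title[The Picard series of stochastic Schr\"odinger equations]{On the convergence of the Picard series for subcritical stochastic Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic Schr\"odinger equation, fractional noise, probabilistic scaling, tree expansion}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation on $\T^d$ with an arbitrary Wick-ordered polynomial nonlinearity, a Gaussian initial condition, and an additive noise that is white or fractional in time. We prove that its ordinary Picard series converges absolutely, almost surely, on a random time interval. For $u^p\overline u^q$ with $p\neq q$ and $p+q\geq3$, this gives local wellposedness in every dimension and at every regularity above the probabilistic scaling exponent $-1/(p+q-1)$. For $|u|^{2p}$, it covers every regularity above $-1/(2p)$.

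The full subcritical range had been reached by Deng, Nahmod and Yue for gauge-invariant equations without forcing. Our proof is self-contained and uses no paracontrolled or random-tensor ansatz. On the circle, with a noise that is white in space, it applies to all quadratic and cubic nonlinearities for every Hurst index $H>\frac12$.
\end{abstract}

\maketitle

\section{Presentation of the problem}

The subject of this paper is the local wellposedness of
\begin{equation}\label{eq:formal}
(\imath\partial_t-\Delta)u=\sum_{(p,q)\in\cd}\lambda_{p,q}\,u^p\overline u^q+\dot B,\qquad u(0)=\phi+\Phi,\qquad t\geq0,\ x\in\T^d .
\end{equation}
Here $d\geq1$, and $\cd$ is a finite set of pairs of nonnegative integers with $p+q\geq1$, of maximal degree $m:=\max_\cd(p+q)\geq2$. The function $\phi$ is deterministic. The random inputs are
\[
\dot B(t,x)=\sum_{k\in\Z^d}\sigma_k\,\dot\beta^{(k)}_t e^{\imath k\cdot x},\qquad \Phi(x)=\sum_{k\in\Z^d}\sigma_k'\,g_k\,e^{\imath k\cdot x}.
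\]
The $g_k$ are standard complex Gaussian variables, the $\beta^{(k)}$ are standard complex fractional Brownian motions of Hurst index $H\in(0,1)$, and all are independent. When $d=1$, we also allow the $\beta^{(k)}$ to be real. The deterministic weights satisfy, for some $\alpha\in(0,\frac d2]$,
\begin{equation}\label{eq:weights}
|\sigma_k|\lesssim\jb k^{2H-1-\alpha},\qquad|\sigma'_k|\lesssim\jb k^{-\alpha}.
\end{equation}
The linear solution $\Psi$, defined by $(\imath\partial_t-\Delta)\Psi=\dot B$ and $\Psi(0)=\Phi$, then takes values in $H^s$ for $s<\alpha-\frac d2$, and in general it is not a function. Since \eqref{eq:weights} consists of upper bounds, smoother or vanishing inputs are included. A noise that is white in space corresponds to $\alpha=2H-1$.

\begin{notation}
We use the following conventions.

\noindent$\bullet$ The torus $\T^d=(\R/2\pi\Z)^d$ has total measure one, $f_k$ is the $k$-th Fourier coefficient of $f$, and $\jb k=(1+|k|^2)^{1/2}$.

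\noindent$\bullet$ $\ca$ is the Wiener algebra, with norm $\|f\|_\ca=\sum_k|f_k|$.

\noindent$\bullet$ In $\Z^d$ or in $\Z$, we set $A_2=\{\jb k\leq2\}$ and $A_N=\{N/2<\jb k\leq N\}$ for $N=4,8,\dots$

\noindent$\bullet$ For $n\geq1$, we obtain $\dot B^{(n)}$, $\Phi^{(n)}$, $\Psi^{(n)}$ by keeping the modes $\jb k\leq2^n$.

\noindent$\bullet$ For a complex number $z$, we write $z^+=z$ and $z^-=\overline z$.
\end{notation}

\subsection{Renormalization and the Picard series}

Introduce the Hermite polynomials and their versions ordered with respect to the mass:
\[
\mathscr H_{p,q}(z;c):=\sum_{j\geq0}(-c)^j\,j!\binom pj\binom qj z^{p-j}\overline z^{\,q-j},\qquad W_{p,q}(u):=\mathscr H_{p,q}\big(u;\|u\|_{L^2}^2\big).
\]
Thus $W_{1,1}(u)=|u|^2-\int|u|^2$ as in \cite{Liu}, and $W_{2,1}(u)=(|u|^2-2\int|u|^2)u$ as in \cite{Bo,FOW}. The powers $u^p$ and $\overline u^q$ are unchanged. We study the approximations
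\begin{equation}\label{eq:approx}
(\imath\partial_t-\Delta)u^{(n)}=\sum_{(p,q)\in\cd}\lambda_{p,q}(t)\,W_{p,q}(u^{(n)})+\dot B^{(n)},\qquad u^{(n)}(0)=\phi+\Phi^{(n)},
\end{equation}
with continuous complex coefficients $\lambda=(\lambda_{p,q})$. For $\phi\in\ca$, there is a unique maximal mild solution with values in $\ca$. Iterating Duhamel's formula produces the \emph{Picard series}
\begin{equation}\label{eq:picard}
\sum_{V\geq0}u^{(n)}_V,\qquad u^{(n)}_0=e^{-\imath t\Delta}\phi+\Psi^{(n)},
\end{equation}
where $u_V^{(n)}$ collects the terms of degree $V$ in $(\lambda,\overline\lambda)$.

\subsection{Earlier results and related questions}

The classical approach \cite{Bo,DPD} keeps the first term of \eqref{eq:picard} and solves for a smoother remainder. In this way, Deya, Fukuizumi and Thomann \cite{DFT} treated $|u|^2$ on the circle; for a noise that is white in space, their condition is $H>\frac58$. Deya \cite{De} showed that this strategy breaks down for $H\leq\frac9{16}$. He asked for a method covering all $H>\frac12$, and pointed out that for $u^p\overline u^q$ the analysis depends strongly on $(p,q)$. Adding finitely many terms is of limited help, because high--low interactions stop gaining regularity; see \cite{BOP,DNY}.

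The reference exponent for a nonlinearity of degree $m$ is the probabilistic scaling $-1/(m-1)$ of Deng, Nahmod and Yue. Their theory of random tensors \cite{DNY} reaches every regularity above it for $|u|^{m-1}u$, with $m$ odd, Gaussian data and no forcing. This is the work closest to ours. It mentions stochastic forcing as a natural variant, but its theorems concern random data. Outside the gauge-invariant class, Liu \cite{Liu} treated $|u|^2$ on $\T^2$ above regularity $-\frac12$.

For $|u|^2u$ on the circle, deterministic Fourier--Lebesgue estimates cover the subcritical range; see Christ \cite{Ch} and, with forcing, Forlano, Oh and Wang \cite{FOW}. For that equation, a recent preprint \cite{De2} uses integrability to treat white-noise data, which are critical.

These results lead to three questions.

\smallskip
\noindent$\mathbf{(Q1)}$ Do the solutions of \eqref{eq:approx} converge down to the probabilistic scaling, for a general nonlinearity and in the presence of noise?

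\smallskip
\noindent$\mathbf{(Q2)}$ Which expansion should replace the first-order one?

\smallskip
\noindent$\mathbf{(Q3)}$ Can the counterterms be chosen explicitly, that is, independently of the solution?

\subsection{Objective of the study}

We answer $\mathbf{(Q1)}$ positively for every polynomial of degree $m\geq3$ that does not contain the monomial $|u|^m$. Our answer to $\mathbf{(Q2)}$ is that \emph{the Picard series itself converges}. We answer $\mathbf{(Q3)}$ for gauge-invariant Hamiltonian equations with a noise that is white in time.

\section{Main results}

\subsection{Questions (Q1) and (Q2): convergence of the series}

Set
\[
\nu_{p,q}:=\begin{cases}p+q-1&\text{if }p\neq q,\\ p+q&\text{if }p=q,\end{cases}\qquad\nu:=\max_\cd\nu_{p,q},\qquad\alpha_*:=\max\Big(0,\frac d2-\frac1\nu\Big).
\]

\begin{theorem}\label{thm:main}
Assume that $\alpha>\alpha_*$. Let $s<\alpha-\frac d2$, and write $\|\cdot\|_T$ for the norm of $C([0,T];H^s)$. There exist $c,\delta>0$, $\theta\in(0,\frac12)$ and a random variable $R\geq1$ with finite moments of all orders such that, almost surely, the following holds for all $\phi\in\ca$, $\lambda\in C^\theta([0,1];\mathbb C^\cd)$ and $T\in(0,1]$ satisfying
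\begin{equation}\label{eq:time}
T^\delta\,(1+\|\lambda\|_{C^\theta})\,(R+\|\phi\|_\ca)^m\leq c .
\end{equation}

\noindent$(i)$ For every $n$, the series \eqref{eq:picard} converges absolutely in $C([0,T];\ca)$, and its sum is $u^{(n)}$.

\smallskip
\noindent$(ii)$ For all $V,n\geq1$, one has $\|\Psi^{(n)}\|_T\leq R$, $\|\Psi^{(n+1)}-\Psi^{(n)}\|_T\leq R2^{-\delta n}$ and
\[
\|u_V^{(n)}\|_T\leq2^{-V},\qquad\|u_V^{(n+1)}-u_V^{(n)}\|_T\leq2^{-V-\delta n}.
\]
Consequently, each $u_V^{(n)}$ has a limit $u_V$, and $u^{(n)}$ converges in $C([0,T];H^s)$ to the absolutely convergent series $u=\sum_{V\geq0}u_V$.

\smallskip
\noindent$(iii)$ If $\lambda'$ also satisfies \eqref{eq:time}, then $\|u^{(n)}[\lambda]-u^{(n)}[\lambda']\|_T\leq\|\lambda-\lambda'\|_{C^\theta}$ for every $n$.
\end{theorem}

It follows from \eqref{eq:approx} that the renormalized nonlinearity converges as a space-time distribution. The limit $u$ solves the equation in this sense. For the model of \cite{De}, taking $\alpha=2H-1$ gives the next statement.

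\begin{corollary}\label{cor:circle}
Let $d=1$, $\Phi=0$, $\sigma_k\equiv1$ and $H\leq\frac34$. Consider the single nonlinearity $W_{p,q}$, with $p+q\geq2$. The solutions of \eqref{eq:approx} converge almost surely in $C([0,T];H^s)$, for $s<2H-\frac32$ and a random $T>0$, provided that
\[
H>\begin{cases}\frac12&\text{if }p+q\in\{2,3\},\\[2pt]\frac34-\frac1{2(p+q-1)}&\text{if }p+q\geq4,\ p\neq q,\\[2pt]\frac34-\frac1{4p}&\text{if }p=q\geq2.\end{cases}
\]
\end{corollary}

\subsection{Question (Q3): explicit counterterms}

\begin{theorem}\label{thm:explicit}
Let $H=\frac12$, let the $\beta^{(k)}$ be complex, and let $q\geq1$, $\lambda\in\R$, $\phi\in\ca$. Assume that $\alpha>\max(\frac d2-\frac1{2q},\frac d4)$, and let $s<\alpha-\frac d2$. Set $c_n(t):=\E\|\Psi^{(n)}(t)\|_{L^2}^2$. Then, almost surely, there is $T>0$ such that the solutions of
\begin{equation}\label{eq:explicit}
(\imath\partial_t-\Delta)u^{(n)}=\lambda\,\mathscr H_{q+1,q}\big(u^{(n)};c_n(t)\big)+\dot B^{(n)},\qquad u^{(n)}(0)=\phi+\Phi^{(n)},
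\end{equation}
all exist on $[0,T]$ and converge in $C([0,T];H^s)$.
\end{theorem}

Unless $d=q=1$, the hypothesis on $\alpha$ is exactly subcriticality. For $\dot B=0$, we recover the convergence statement of \cite[Theorem 1.1]{DNY} in negative Sobolev norms, in the version where only the data are truncated.

\begin{remark}[The case $p=q$]
For $|u|^{2p}$, we stop at regularity $-\frac1{2p}$, short of the scaling exponent. Some loss is unavoidable with this renormalization. Indeed, for $d=1$, $\phi=\dot B=0$ and $\sigma'_k=\jb k^{-\alpha}$, Wick's formula gives
\[
\E\int_\T W_{2,2}(\Psi^{(n)})=-2\sum_{\jb k\leq2^n}\jb k^{-4\alpha}.
\]
Hence the Gaussian polynomial $\int_\T u_1^{(n)}$ diverges for $\alpha\leq\frac14=\alpha_*$, and Theorem \ref{thm:main} is sharp for $|u|^4$ on the circle. We do not claim optimality for every monomial.
\end{remark}

\begin{remark}[Scope]
The counterterms in Theorem \ref{thm:main} involve the mass of the solution. When $pq\neq0$, they are therefore not explicit in the sense required in \cite{DFT,De}. Corollary \ref{cor:circle} does not include space-time white noise. As in \cite{DNY}, the solution is characterized as the limit of its approximations; we prove no uniqueness statement in a function class.
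\end{remark}

Let us describe the idea of the proof. The moments of an iterate of order $V$ carry a factorial in $V$, so they cannot be summed. We estimate the iterates pathwise instead, by induction on the largest frequency of their Gaussian factors. A large tree is cut into pieces that are still large enough to pay for the cuts. In each piece, a pigeonhole argument finds a frequency threshold lying, on average, far below the frequencies that exceed it. Everything under the threshold is controlled by the induction hypothesis. Wick's formula is applied only above it, where factorials and powers of the threshold are harmless.

Several ingredients come from earlier work. The tree expansion and its time integrals are as in \cite{Ch,DH}, and counting frequencies vertex by vertex on a graph is in the spirit of \cite{DH2}. Conditioning on low frequencies, the treatment of pairings in $W_{p,q}$ and the three-vector divisor estimate follow \cite{Bo,DNY}. The tree cutting is the classical one of \cite{Br}.

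Section \ref{sec:trees} states the bound on trees, Proposition \ref{prop:key}, and Section \ref{sec:key} proves it. Sections \ref{sec:main} and \ref{sec:explicit} contain the proofs of the two theorems. The appendix treats the linear solution.

\smallskip
\emph{From now on, we fix $\gamma$ with $\max(\alpha_*,s+\frac d2)<\gamma<\alpha$. Constants may depend on $d,\cd,H,\alpha,\gamma,s$ and on the constants in \eqref{eq:weights}, but never on a tree.}

\section{The tree expansion}\label{sec:trees}

\subsection{Decomposition of the linear solution}

A \emph{label} is a triple $\fl=(\varkappa,N,\Lambda)$ with $\varkappa\in\{1,2,3,4\}$ and $N,\Lambda\in\{2,4,8,\dots\}$. Here $N$ and $\Lambda$ are the sizes of the space and time frequencies of the noise. The \emph{height} of the label is $h:=\log_2(N\Lambda)$. We set $\ck_\fl:=\{(k,j)\in A_N\times\Z:|j|\leq4^h\}$, so that $|\ck_\fl|\leq2^{Ch}$.

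\begin{lemma}\label{lem:linear}
Possibly after enlarging the probability space, there exist $\epsilon\in(0,1)$ and centered, jointly Gaussian variables $X^\fl_{k,j}$, $(k,j)\in\ck_\fl$, with the following properties.

\noindent$(a)$ One has $e^{\imath t\Delta}\Psi(t)=\sum_\fl\psi^\fl(t)$, where $\psi^\fl_k(t)=t^{e(\fl)}\sum_jX^\fl_{k,j}e^{\imath jt}$ and $e(\fl)\in\{0,1\}$.

\noindent$(b)$ The families corresponding to distinct pairs $(k,\Lambda)$ are independent.

\noindent$(c)$ If $\fl$ and $\fl'$ have the same $(N,\Lambda)$, then
\[
\sum_{j,j'}\sup_k\Big|\E\big[X^\fl_{k,j}\overline{X^{\fl'}_{k,j'}}\big]\Big|+\sum_{j,j',k}\Big|\E\big[X^\fl_{k,j}X^{\fl'}_{k,j'}\big]\Big|\lesssim N^{-2\gamma}2^{-4\epsilon h}.
\]

\noindent$(d)$ For every $P<\infty$, $\big(\E\sup_{[0,1]}|\psi^\fl_k|^P\big)^{1/P}\lesssim_PN^{-\gamma}2^{-\epsilon h}$.
\end{lemma}

The proof is given in Appendix \ref{app:linear}.

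\subsection{The nonlinearity in Fourier coordinates}

Let $\mu=p+q$, and let $\iota_1,\dots,\iota_\mu$ consist of $p$ plus signs followed by $q$ minus signs. There are $j!\binom pj\binom qj$ ways to form $j$ disjoint pairs of indices with opposite signs. Hence
\begin{gather*}
W_{p,q}(u)_k=C_m\sum_{\sum\iota_ik_i=k}c_{p,q}(k_1,\dots,k_\mu)\prod_iu_{k_i}^{\iota_i},\\
c_{p,q}:=\frac1{C_m}\sum_\pi(-1)^{|\pi|}\prod_{\{i,i'\}\in\pi}\mathbf 1_{\{k_i=k_{i'}\}},
\end{gather*}
where $\pi$ runs over all such families of pairs, and $C_m$ is chosen so that $|c_{p,q}|\leq1$.

Call $(k_1,\dots,k_\mu)$ \emph{admissible} if, whenever $k_i=k_{i'}$ and $\iota_i=-\iota_{i'}$, a third index carries the same value. If this fails for a pair $\{i,i'\}$, adding or removing that pair cancels the terms of $c_{p,q}$ two by two. Thus $c_{p,q}$ is supported on admissible tuples.

\subsection{Trees and resonant sums}

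By a \emph{tree} we mean a finite rooted planar tree, with at least one inner vertex, carrying the following structure.

\noindent$\bullet$ Each inner vertex $v$ has a type $(p,q)\in\cd$ and $p+q$ children.

\noindent$\bullet$ Each node $x$ has a sign $\iota_x$. The first $p$ children of $v$ have sign $\iota_v$, and the others have sign $-\iota_v$.

\noindent$\bullet$ Each leaf $\ell$ is either \emph{fixed} or \emph{random}. A random leaf has a label $\fl_\ell$, with spatial size $N_\ell$ and height $h_\ell$.

\smallskip
Let $|\tau|$ be the number of inner vertices of $\tau$, and $\nn(\tau)$ its number of random leaves. Define its \emph{height}, \emph{weight} and \emph{size} by
\[
h(\tau):=\max_{\ell\text{ random}}h_\ell,\qquad w(\tau):=\sum_{\ell\text{ random}}h_\ell,\qquad z(\tau):=w(\tau)+|\tau|,
\]
with $\max\emptyset=0$. Put $\ck_\tau:=\prod_{\ell\text{ random}}\ck_{\fl_\ell}$, so that $|\ck_\tau|\leq2^{Cw(\tau)}$.

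Let $\bk=(k_\ell,j_\ell)_\ell\in\ck_\tau$, and let $\bff$ assign a momentum $k_\ell\in\Z^d$ to each fixed leaf. The momenta and resonance functions of the inner vertices are defined by
\begin{gather*}
\iota_vk_v=\sum_{x\text{ child of }v}\iota_xk_x,\\
\Omega_v(\bk,\bff)=\sum_{x\text{ child of }v}\iota_x|k_x|^2-\iota_v|k_v|^2+\sum_{\ell\text{ random child of }v}\iota_\ell j_\ell .
\end{gather*}
Let $c_v$ be the coefficient $c_{p,q}$ evaluated at the momenta of the children of $v$.

A \emph{datum} is a triple $\ba=(k,\bff,\bO)$, with $k\in\Z^d$ and $\bO=(\Omega_v)\in\Z^{|\tau|}$. Denoting the root by $o$, we set
\[
c_\ba(\bk):=\mathbf 1_{\{k_o=k\}}\prod_vc_v\mathbf 1_{\{\Omega_v(\bk,\bff)=\Omega_v\}},\qquad S(\tau,\ba):=\sum_{\bk\in\ck_\tau}c_\ba(\bk)\prod_{\ell\text{ random}}\big(X^{\fl_\ell}_{k_\ell,j_\ell}\big)^{\iota_\ell}.
\]
Finally, let $\kappa:=\iota_ok-\sum_{\ell\text{ fixed}}\iota_\ell k_\ell$. On the support of $c_\ba$, this equals $\sum_{\ell\text{ random}}\iota_\ell k_\ell$.

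\begin{proposition}\label{prop:key}
There is a random variable $R\geq1$ with finite moments of all orders such that, almost surely, for every tree $\tau$ and every datum $\ba$,
\[
|S(\tau,\ba)|\leq R^{\nn(\tau)}\,2^{|\tau|-\frac\epsilon2w(\tau)}\,\jb\kappa^{-\gamma}.
\]
\end{proposition}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

\subsection{Induction on the height}

Let $K\geq1$ be a constant, to be fixed in Step 1, and set $\zeta:=1/(4K)$. Let $J_0$ be a sufficiently large power of $2$, and let $J$ run over $J_0,2J_0,4J_0,\dots$ For constants $C_0,C_2$ chosen below, put
\[
R_0:=2^{C_0J_0},\qquad\eta_{J_0}:=0,\qquad\eta_J:=\eta_{J/2}+C_2J^{-\zeta}.
\]
Since $J_0$ is large, $\eta_J\leq\epsilon/2$ for all $J$. Consider the property
\begin{equation}\tag{$\mathbf B_J$}
|S(\tau,\ba)|\leq R_0^{\nn(\tau)}\,2^{-\epsilon w(\tau)+\eta_Jz(\tau)}\jb\kappa^{-\gamma}\quad\text{for all }(\tau,\ba)\text{ with }h(\tau)\leq J .
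\end{equation}
We shall show that all the $(\mathbf B_J)$ hold outside an event of probability $O(2^{-J_0^5})$. The proposition follows by taking $R=2^{C_0J_0}$ for the smallest $J_0$ for which they all hold.

\medskip
\noindent\textbf{Step 0: initialization.} There are at most $2^{CJ_0}$ variables $X^\fl_{k,j}$ of height at most $J_0$, and their variances are bounded. Outside an event of probability $2^{-J_0^5}$, they all have modulus at most $2^{J_0}$. Moreover $|\ck_\tau|\leq2^{Cw}$, and $\jb\kappa\leq2^{2w}$ whenever $c_\ba\neq0$. Since $w\leq J_0\nn$, property $(\mathbf B_{J_0})$ holds for a suitable $C_0$.

\medskip
\noindent\textbf{Step 1: small trees.} Let $J>J_0$. Call $\tau$ \emph{small} if
\[
J/2<h(\tau)\leq J\qquad\text{and}\qquad z(\tau)\leq(m+1)J^{1+\zeta}.
\]
We claim that, outside an event of probability $2^{-J^5}$, property $(\mathbf B_{J/2})$ implies
\begin{equation}\label{eq:small}
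|S(\tau,\ba)|\leq R_0^{\nn(\tau)}\,2^{-\epsilon w(\tau)+\eta_{J/2}z(\tau)}\jb\kappa^{-\gamma}
\end{equation}
for every small $\tau$ and every $\ba$.

Fix $\tau$ and $\ba$. By Lemma \ref{lem:gap} below, there is $h_*\in[\sqrt J,J/4]$, depending only on $\tau$, such that
\begin{equation}\label{eq:gap}
w'\geq Kh_*\nn',\qquad\text{where}\quad\nn':=\#\{\ell:h_\ell>h_*\}\geq1,\quad w':=\sum_{h_\ell>h_*}h_\ell .
\end{equation}
Call a random leaf \emph{high} if $h_\ell>h_*$, and \emph{low} otherwise. Put $L:=2^{h_*}$ and $r:=J^5$. As $J$ is large, $\nn\leq z\leq J^2$ and $r\leq L$.

Write $\bk'$ for the high coordinates of $\bk$, and $X_\ell$ for the Gaussian factor of the leaf $\ell$. Summing first over the low coordinates gives
\[
S(\tau,\ba)=\sum_{\bk'\in\Sigma}G(\bk')\prod_{\ell\text{ high}}X_\ell^{\iota_\ell},
\]
where $\Sigma$ is the projection of the support of $c_\ba$ onto the high coordinates.

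The coefficient $G(\bk')$ is itself a resonant sum $S(\tau',\ba')$. The tree $\tau'$ is obtained by turning the high leaves into fixed leaves. The datum $\ba'$ gives them the momenta $k_\ell$, and subtracts $\iota_\ell j_\ell$ from the value $\Omega_v$ of their parents. Since $h(\tau')\leq J/2$, property $(\mathbf B_{J/2})$ implies
\[
|G(\bk')|\leq\Gamma:=R_0^{\nn}\,2^{-\epsilon(w-w')+\eta_{J/2}z}.
\]
Let $\widetilde S$ be the sum obtained by replacing $G$ with $G\mathbf 1_{\{|G|\leq\Gamma\}}$. It equals $S(\tau,\ba)$ when $(\mathbf B_{J/2})$ holds. By Lemma \ref{lem:linear}$(b)$, its coefficients are independent of the high variables.

To compute $\E|\widetilde S|^{2r}$, take $2r$ copies of $\tau$ and reverse all signs in $r$ of them. Wick's formula gives
\begin{equation}\label{eq:wick}
\E|\widetilde S|^{2r}\leq\Gamma^{2r}\sum_\cp\ \sum_{\Sigma^{2r}}\ \prod_{\{\ell,\ell'\}\in\cp}\big|\E[X_\ell^{\iota_\ell}X_{\ell'}^{\iota_{\ell'}}]\big|,
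\end{equation}
where $\cp$ runs over the perfect matchings of the $2r\nn'$ high leaves. There are at most $(2r\nn')^{r\nn'}\leq L^{3r\nn'}$ of them. In a nonzero term, the two leaves of a pair $e$ have the same momentum $k_e$ and the same $(N,\Lambda)$. We write $N_e$ for their common spatial size. Call $e$ \emph{opposite} if the two signs differ, and \emph{parallel} otherwise.

Fix $\cp$, and bound the covariance of each opposite pair by its supremum over $k_e$. Once all the $j_\ell$ and the momenta of the parallel pairs are given, Lemma \ref{lem:global} below shows that the momenta of the opposite pairs can be chosen in at most
\begin{equation}\label{eq:count}
L^{Cr\nn'}\jb\kappa^{-2\gamma r}\prod_{e\in\cp}N_e^{2\gamma}
\end{equation}
ways. We then sum over the $j_\ell$ and the parallel momenta with Lemma \ref{lem:linear}$(c)$. The heights of the pairs add up to $rw'$, so
\[
\E|\widetilde S|^{2r}\leq\Big(\Gamma\,L^{C_1\nn'}\,2^{-2\epsilon w'}\jb\kappa^{-\gamma}\Big)^{2r},
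\]
with $C_1$ independent of $K$ and $J$. We now fix $K:=(C_1+1)/\epsilon$. By \eqref{eq:gap}, $2L^{C_1\nn'}\leq2^{\epsilon w'}$. Markov's inequality then shows that $\widetilde S$ obeys the bound \eqref{eq:small} outside an event of probability $4^{-r}$.

There are at most $2^{CJ^3}$ small trees. For each of them, $\widetilde S$ and (when $c_\ba\neq0$) $\kappa$ depend on $\ba$ only through the function $c_\ba$. By Lemma \ref{lem:patterns} below, there are at most $2^{CJ^4}$ such functions. Since $r=J^5$, a union bound proves the claim.

\medskip
\noindent\textbf{Step 2: arbitrary trees.} Assume $(\mathbf B_{J/2})$, and assume \eqref{eq:small} for all small trees. Let $h(\tau)\leq J$, and put $Z:=J^{1+\zeta}$. An inner vertex and its random children contribute at most $1+mJ\leq Z$ to the size.

If $z(\tau)>(m+1)Z$, choose an inner vertex, as far from the root as possible, whose subtree has size at least $Z$. This subtree has size at most $(m+1)Z$. Remove it, put a fixed leaf of the same sign in its place, and repeat. After $I\leq z(\tau)/Z$ cuts we obtain trees $\tau_0,\dots,\tau_I$ of size at most $(m+1)Z$, where $\tau_0$ contains the root. The quantities $\nn,w,z$ are additive over these pieces. Each piece is small or has height at most $J/2$, so each satisfies \eqref{eq:small}.

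Let $\kappa_i$ be the total signed momentum of the random leaves of $\tau_i$. It takes at most $2^{CJ}$ values. Together with $\ba$, the vectors $\kappa_1,\dots,\kappa_I$ determine the momenta at the cuts, and hence a datum $\ba_i$ for each piece. Therefore
\[
S(\tau,\ba)=\sum_{\kappa_1,\dots,\kappa_I}\ \prod_{i=0}^IS(\tau_i,\ba_i).
\]
Since $\kappa=\sum_i\kappa_i$, we have $\jb\kappa\leq2^I\prod_i\jb{\kappa_i}$. Thus $\tau$ satisfies \eqref{eq:small} up to a factor $2^{C_2JI}\leq2^{C_2J^{-\zeta}z(\tau)}$, for a suitable $C_2$. This is $(\mathbf B_J)$.

The exceptional probabilities add up to $O(2^{-J_0^5})$, which completes the proof.\qed

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lem:gap}
If $J$ is large enough, every small tree has a threshold $h_*\in[\sqrt J,J/4]$ satisfying \eqref{eq:gap}.
\end{lemma}

\begin{proof}
Let $f(x):=\sum_\ell(h_\ell-x)_+$. Off a finite set, $-f'(x)=\#\{\ell:h_\ell>x\}$. If no threshold exists, then $f(x)\leq-Kxf'(x)$ almost everywhere on $[\sqrt J,J/4]$, so $x^{1/K}f(x)$ is nonincreasing there. As $h(\tau)>J/2$, we get
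\[
w(\tau)\geq f(\sqrt J)\geq(\sqrt J/4)^{1/K}f(J/4)\geq\tfrac1{16}J^{1+2\zeta}.
\]
For large $J$, this contradicts $w(\tau)\leq(m+1)J^{1+\zeta}$.
\end{proof}

The next lemma is an elementary instance of the counting of zero patterns \cite{RBG}.

\begin{lemma}\label{lem:patterns}
For a tree of size $z$, there are at most $2^{Cz^2}$ distinct functions $c_\ba$ on $\ck_\tau$.
\end{lemma}

\begin{proof}
Suppose that $c_\ba(\bk^0)\neq0$. Then $c_\ba$ is determined by $\bk^0$ and by the list of those equations
\[
\Omega_v(\bk,\bff)=\Omega_v(\bk^0,\bff),\qquad k_x(\bk,\bff)=k_{x'}(\bk,\bff)\qquad(\bk\in\ck_\tau,\ x,x'\text{ siblings})
\]
that $\bff$ satisfies. For given $\bk^0$, these are at most $2^{Cz}$ equations in $D\leq Cz$ real unknowns. They are affine, because the terms quadratic in $\bff$ cancel. The list is determined by its common solution set, an affine space defined by at most $D$ of the equations. Hence there are at most $(2^{Cz}+1)^D$ lists for each $\bk^0$.
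\end{proof}

We turn to the lattice point estimates, starting with a single vertex. Let $(p,q)\in\cd$ with $\mu=p+q\geq2$. Let $\iota_1,\dots,\iota_\mu$ comprise $p$ signs of one kind and $q$ of the other. Let $\mathcal T$ be the edge set of a spanning tree on $\{1,\dots,\mu\}$. For $f=\{a,b\}\in\mathcal T$ with $a<b$, put $\mathbf e_f:=\mathbf 1_a-\mathbf 1_b$.

\begin{lemma}\label{lem:local}
Let $k_1^0,\dots,k_\mu^0\in\Z^d$, $E\in\Z$, and $M_f\geq1$ for $f\in\mathcal T$. The number $\mathcal N$ of admissible tuples satisfying $\sum_i\iota_i|k_i|^2=E$ and
\[
\iota_ik_i=\iota_ik_i^0+\sum_{f\in\mathcal T}\mathbf e_f(i)\,y_f,\qquad y_f\in\Z^d,\quad|y_f|\leq M_f,
\]
is at most $C\prod_fM_f^{2\gamma}$, uniformly in $k^0$ and $E$.
\end{lemma}

\begin{proof}
For $F\subset\mathcal T$, let $M(F):=\prod_{f\in F}M_f$, and let $M:=M(\mathcal T)$. Write $A\lessapprox B$ if $A\lesssim_\varepsilon M^\varepsilon B$ for every $\varepsilon>0$. Assume that $\mathcal N>0$, put $\cg:=M^d/\mathcal N$, and call $F$ \emph{good} if $M(F)\lessapprox\cg^{|F|/2}$.

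Disjoint unions of good sets are good. To show that $F$ is good, it suffices to freeze the other variables and find $\lessapprox M(F)^{d-2/|F|}$ solutions. If $\mathcal T$ is good, then $\mathcal N\lessapprox M^{d-2/(\mu-1)}$.

\smallskip
\noindent\emph{A divisor bound.} Let $Q$ be $XY$, $X^2+Y^2$ or $X^2+XY+Y^2$. Suppose that the real conic $Q+aX+bY+c=0$ contains no line. Then it has $O_\varepsilon(B^\varepsilon)$ integer points in any square of side $B\geq1$.

Indeed, translate the square near the origin. If there are three integer points, they are not collinear. By Cramer's rule, $a,b,c$ are then rational, with numerators and denominators of polynomial size in $B$. Completing the square and clearing denominators leads to $Q(X',Y')=n_0$, with $n_0\neq0$ of polynomial size. We conclude by the divisor bound in $\Z$, $\Z[\imath]$ or $\Z[e^{2\imath\pi/3}]$.

\smallskip
\noindent\emph{(1) Two adjacent edges form a good set.} Let their sizes be $M_1\geq M_2$. Three momenta vary, with a fixed signed sum, and two of them lie in balls of radii $M_1$ and $M_2$. We must find $\lessapprox(M_1M_2)^{d-1}$ solutions. If the three signs agree, we freeze $d-1$ coordinates of both variables and use the divisor bound for $X^2+XY+Y^2$.

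Otherwise, number the momenta so that $k_1-k_2+k_3=A$ is fixed, and put $X=k_1-A$, $Y=k_3-A$. The quadratic equation prescribes $X\cdot Y$. Two of the vectors $X,Y,X+Y$ lie in balls of radii $M_1,M_2$. There are three cases.

\noindent$\bullet$ If $X=0$, then $k_1=A$ and $k_2=k_3$. By admissibility, this common value is $A$ or one of the frozen momenta. This gives $O(1)$ solutions, and so does $Y=0$.

\noindent$\bullet$ If $X^iY^i\neq0$ for some coordinate $i$, we freeze the other coordinates and use the divisor bound for $XY$.

\noindent$\bullet$ Otherwise, $X$ and $Y$ are nonzero with disjoint supports, so $d\geq2$. In each coordinate one of them vanishes, which leaves $O(M_1)$ choices. The vector confined to the ball of radius $M_2$ is nonzero, and a coordinate in its support leaves only $O(M_2)$ choices. The total is $O(M_1^{d-1}M_2)$.

This proves (1). As a consequence, \emph{every subtree with an even number of edges is good}. Indeed, root it, and pair the edge of a deepest leaf with the edge of a sibling if there is one, or else with the edge above. What remains is connected, and we iterate. The lemma follows for odd $\mu$, since $2\gamma>d-2/(\mu-1)$.

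If $\mu$ is even, we may add an index with a very distant momentum, attached by an edge of size $1$. The odd case then gives $\mathcal N\lessapprox M^{d-2/\mu}$. This suffices if $p=q$, or if $(d,\mu)=(1,2)$. We exclude these cases from now on, and show that $\mathcal T$ is good. Call an edge \emph{pure} if its ends have the same sign, and \emph{mixed} otherwise.

\smallskip
\noindent\emph{(2) If $d\geq2$, a pure edge is good. If $d=1$, two disjoint pure edges of the same sign form a good set.} Both statements follow from the divisor bound for $X^2+Y^2$, after freezing $d-2$ coordinates in the first case.

\smallskip
\noindent\emph{(3) If $d=1$, a path $f=\{1,2\}$, $f'=\{2,3\}$, $f''=\{3,4\}$ with $f$ pure and $f''$ mixed is good.} We must find $\lessapprox(M_fM_{f'}M_{f''})^{1/3}$ solutions. By (1), their number is $\lessapprox\min(M_f,M_{f''})$. We may thus assume $M_{f'}\leq\min(M_f,M_{f''})$. It is then enough to prove the bound $(M_{f'}M_{f''})^{1/2}$, and to take its weighted geometric mean with $M_f$.

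Say $\iota_1=\iota_2=+$. Put $X=k_1-k_2$ and $Y=\iota_3k_3+\iota_4k_4$, so that $k_1+k_2=A-Y$ with $A$ fixed. With $U=Y-2A+2k_3+2k_4$, the equation becomes
\[
X^2+YU=c .
\]
Here $X,Y,U$ lie in intervals of lengths $O(M_f)$, $O(M_{f'})$, $O(M_{f''})$. If $Y=0$, then $k_3=k_4$ and $X^2=c$, and admissibility leaves $O(1)$ solutions.

Fix $Y=\pm a^2Y_*\neq0$, with $Y_*$ squarefree. If there are three solutions $X_1,X_2,X_3$, then $Y$ divides their Vandermonde determinant. In that case $|Y|\lesssim M_f^3$, and $Y$ has $\lessapprox1$ divisors. Every solution satisfies $Y\mid(X-X_1)(X+X_1)$. Hence $Y_1\mid X-X_1$ and $Y_2\mid X+X_1$ for some factorization $|Y|=Y_1Y_2$. This fixes $X$ modulo $\operatorname{lcm}(Y_1,Y_2)\geq|Y|/a$. The equation also confines $X$ to two intervals of length $O(\sqrt{|Y|M_{f''}})$. In all cases, there are $\lessapprox1+(M_{f''}/Y_*)^{1/2}$ solutions with this $Y$.

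In an interval of length $B\geq1$, a given $Y_*\leq B$ occurs $O(\sqrt{B/Y_*})$ times. Separating $Y_*\leq B$ from $Y_*>B$ gives $\sum_YY_*^{-1/2}\lesssim\sqrt B\log(2B)$. The total is thus $\lessapprox M_{f'}+(M_{f'}M_{f''})^{1/2}$, which proves (3).

\smallskip
\noindent\emph{Conclusion.} Call an edge $f$ \emph{odd} if both components of $\mathcal T\setminus f$ have an odd number of vertices. Then $\mathcal T\setminus f$ is good. If two odd edges $f,f'$ form a good set, then $\mathcal T$ is good, because
\[
M^2=M(\mathcal T\setminus f)\,M(\mathcal T\setminus f')\,M_fM_{f'}.
\]
Since $\mu$ is even, every vertex meets an odd number of odd edges. By (1), we may therefore assume that the odd edges form a perfect matching. One of them is pure, as $p\neq q$. If $d\geq2$, we conclude by (2).

Let $d=1$, so that $\mu\geq4$. If all the odd edges are pure, two of them have the same sign, and (2) applies. Otherwise, by connectedness, some edge joins a pure odd edge to a mixed odd edge. These three edges form a good path by (3). We pair each remaining odd edge with the adjacent edge leading towards this path. This partitions $\mathcal T$ into good sets.
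\end{proof}

\begin{lemma}\label{lem:global}
In \eqref{eq:wick}, fix $\cp$, the integers $j_\ell$ of the high leaves and the momenta of the parallel pairs. The number of choices of the opposite momenta $k_e\in A_{N_e}$ that give an element of $\Sigma^{2r}$ is at most \eqref{eq:count}.
\end{lemma}

\begin{proof}
\emph{Removing the low leaves.} A leaf is said to be below a node $x$ if it belongs to the subtree of $x$. Call an inner vertex \emph{branching} if at least two of its children have a high leaf below them. Each copy has fewer than $\nn'$ branching vertices.

Extend an element of $\Sigma$ to a point of the support of $c_\ba$, and record:

\noindent$\bullet$ for the root and each child of a branching vertex, the sum of $\iota_\ell k_\ell$ over the low leaves below it;

\noindent$\bullet$ for each branching vertex, the sum of $\iota_\ell j_\ell$ over its low children.

\noindent Each recorded quantity is $O(L^2)$. So there are at most $L^{Cr\nn'}$ records for the $2r$ copies, and we fix one.

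For a set $D$ of high leaves, put $P(D):=\sum_{\ell\in D}\iota_\ell k_\ell$. The value of $P$ on each copy is now known. At a branching vertex, the signed momentum of the $i$-th child is $P(D_i)$ plus a known vector, where $D_i$ is the set of high leaves below that child.

\smallskip
\noindent\emph{A sequence of graphs.} Start from the partition $\Pi_0$ of the high leaves into the $2r$ copies. List all branching vertices, with ancestors before descendants. At the $b$-th vertex, obtain $\Pi_b$ from $\Pi_{b-1}$ by splitting the class below this vertex into $D_1,\dots,D_\mu$; empty classes are kept. In the last partition, each class has at most one element. It therefore suffices to count, step by step, the values of $P$ on $\Pi_b$ given its values on $\Pi_{b-1}$.

For dyadic $N\geq2$, let $G_b(N)$ be the multigraph whose vertices are the classes of $\Pi_b$ and whose edges are the opposite pairs with $N_e\geq N$. Let $\rk_b(N)$ be its number of vertices minus its number of components.

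\smallskip
\noindent\emph{One step.} Write $i\sim_Ni'$ if $D_i$ and $D_{i'}$ are connected in $G_b(N)$. These relations become coarser as $N$ decreases. Adding edges in decreasing order of $N$, we build a forest on $\{1,\dots,\mu\}$, with dyadic marks $N_f$, such that the edges with $N_f\geq N$ connect exactly the classes of $\sim_N$. We complete it to a spanning tree $\mathcal T_b$ by edges of mark $1$. Since $G_{b-1}(N)$ is obtained from $G_b(N)$ by identifying $D_1,\dots,D_\mu$,
\begin{equation}\label{eq:rank}
\#\{f\in\mathcal T_b:N_f\geq N\}=\rk_b(N)-\rk_{b-1}(N).
\end{equation}

Compare a solution with a reference solution that has the same values of $P$ on $\Pi_{b-1}$. The differences of the $P(D_i)$ add up to zero, so they can be written uniquely as $\sum_f\mathbf e_f(i)y_f$. Up to sign, $y_f$ is the sum of these differences over one side of $f$.

That side is a union of classes of $\sim_{2N_f}$. Consider the union of the corresponding components of $G_b(2N_f)$. Its other vertices are classes of $\Pi_{b-1}$, on which the two solutions agree. Opposite pairs inside this union cancel, and the parallel momenta are fixed. Hence only the opposite pairs leaving the union contribute to $y_f$, and they have $N_e\leq N_f$. It follows that
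\[
|y_f|\leq2r\nn'N_f\leq L^3N_f .
\]
The momenta of the children form an admissible tuple. Their signed sum is known, and so the value $\Omega_v$ prescribes $\sum_i\iota_i|k_i|^2$. By Lemma \ref{lem:local}, this step offers at most $L^C\prod_{f\in\mathcal T_b}N_f^{2\gamma}$ choices.

\smallskip
\noindent\emph{Multiplying the steps.} The last graph is a matching, so its rank is its number of edges. Let $\operatorname{par}(N)$ be the number of parallel pairs with $N_e\geq N$. Summing \eqref{eq:rank} over $b$ gives
\begin{equation}\label{eq:marks}
\prod_b\prod_{f\in\mathcal T_b}N_f=\prod_{e\in\cp}N_e\ \prod_{N\geq2}2^{-\rk_0(N)-\operatorname{par}(N)}.
\end{equation}
This proves the lemma if $|\kappa|\leq2L^2$.

Otherwise, $|P|\geq|\kappa|-\nn L\geq|\kappa|/2$ on each copy. Let $2\leq N\leq|\kappa|/(2L)$. Each copy then contains a high leaf with $N_\ell\geq N$ that is not in an opposite pair internal to the copy. Thus each of the $2r$ copies is non-isolated in $G_0(N)$ or meets a parallel pair with $N_e\geq N$. Hence $\rk_0(N)+\operatorname{par}(N)\geq r$. The last product in \eqref{eq:marks} is therefore at most $(4L/|\kappa|)^r$, which gives \eqref{eq:count}.
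\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Summation of the series}

The function $U=e^{\imath t\Delta}u^{(n)}$ satisfies
\begin{multline}\label{eq:mild}
U_k(t)=\phi_k+\sum_{\fl:\,N\leq2^n}\psi_k^\fl(t)\\
-\imath C_m\sum_{(p,q)\in\cd}\int_0^t\lambda_{p,q}(t')\sum_{\sum\iota_ik_i=k}c_{p,q}\,e^{\imath t'(\sum\iota_i|k_i|^2-|k|^2)}\prod_iU_{k_i}^{\iota_i}(t')\,dt'.
\end{multline}
Let $\tau$ be a tree with root sign $+$. Define $U^\tau\in C([0,1];\ca)$ by placing $\phi$ at the fixed leaves, $\psi^{\fl_\ell}$ at the random leaves, and the multilinear operator of type $(p,q)$ in \eqref{eq:mild} at each inner vertex. By Lemma \ref{lem:linear}$(d)$, the sum over $\fl$ in \eqref{eq:mild} almost surely converges absolutely in $C([0,1];\ca)$. Hence, for $V\geq1$, $e^{\imath t\Delta}u_V^{(n)}$ is the sum of the $U^\tau$ over the trees with $|\tau|=V$ and all $N_\ell\leq2^n$.

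Grouping terms by their resonance functions, we obtain
\begin{equation}\label{eq:Utau}
U_k^\tau(t)=\sum_\bff\ \prod_{\ell\text{ fixed}}\phi_{k_\ell}^{\iota_\ell}\ \sum_{\bO}I_t(\bO)\,S\big(\tau,(k,\bff,\bO)\big),\qquad I_t(\bO):=\int\prod_vb_v(t_v)e^{\imath t_v\Omega_v}\,dt_v .
\end{equation}
The integral is over $0\leq t_o\leq t$ and $0\leq t_v\leq t_{v'}$, where $v'$ is the parent of $v$. The factor $b_v(t)$ is $(-\imath C_m\lambda_{p,q}(t))^{\iota_v}$ times a power of $t$ of degree at most $m$. In particular, $\|b_v\|_{C^\theta}\lesssim\|\lambda\|_{C^\theta}$.

For given $\bff$, at most $|\ck_\tau|\leq2^{Cw}$ values of $\bO$ contribute to \eqref{eq:Utau}. We apply Lemma \ref{lem:time} below with $\varepsilon$ so small that $|\ck_\tau|^\varepsilon\leq2^{\epsilon w/4}$, and then Proposition \ref{prop:key}. Since $s<0$ and $\gamma-s>\frac d2$, the sum $\sum_k\jb k^{2s}\jb{k-a}^{-2\gamma}$ is bounded uniformly in $a$. A tree with $V$ inner vertices has at most $mV$ leaves. Minkowski's inequality in $\bff$ therefore gives
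\begin{equation}\label{eq:treebound}
\|U^\tau\|_T\leq(C\vartheta)^{|\tau|}\,2^{-\epsilon w(\tau)/4},\qquad\vartheta:=T^\delta\|\lambda\|_{C^\theta}(R+\|\phi\|_\ca)^m .
\end{equation}
Ignoring labels, there are at most $C^V$ trees with $V$ inner vertices. There are at most $4h$ labels of height $h$, so $\sum_\fl2^{-\epsilon h/8}<\infty$. If $c$ in \eqref{eq:time} is small enough, it follows that
\begin{equation}\label{eq:sum}
\sum_{|\tau|=V}2^{\epsilon w(\tau)/8}\|U^\tau\|_T\leq(C\vartheta)^V\leq4^{-V}.
\end{equation}

Every tree contributing to $u_V^{(n+1)}-u_V^{(n)}$ has $w(\tau)\geq n$. Decreasing $\delta$ so that $\delta\leq\epsilon/8$, we obtain the bounds on $u_V^{(n)}$ in $(ii)$. By Lemma \ref{lem:linear}$(d)$, the variable $\sum_\fl2^{\epsilon h/2}\|\psi^\fl\|_{C([0,1];H^s)}$ has finite moments of all orders. Adding it to $R$ gives the bounds on $\Psi^{(n)}$.

For $(i)$, fix $n$. In \eqref{eq:Utau} we then have $|\kappa|\leq mV2^n$. So \eqref{eq:treebound} and \eqref{eq:sum} hold in $C([0,T];\ca)$, for the trees involved, with an extra factor $(3mV2^n)^d$. The sum over all these trees thus converges absolutely in that space. The multilinear operators in \eqref{eq:mild} are bounded there, so we may expand them and rearrange. The sum therefore solves \eqref{eq:mild}, and it equals $U$ by uniqueness.

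Finally, $U^\tau$ is multilinear in the $V$ functions $b_v$. Changing them one at a time bounds the difference of the terms of order $V$ by $V4^{-V}\|\lambda-\lambda'\|_{C^\theta}$. Summing over $V$ gives $(iii)$.\qed

\subsection{Auxiliary lemma}

\begin{lemma}\label{lem:time}
For each $\varepsilon\in(0,\frac12)$, there exist $\theta\in(0,\frac12)$ and $\delta,C>0$ such that, for every tree, every $t\in[0,1]$ and every finite set $F\subset\Z^{|\tau|}$,
\[
\sum_{\bO\in F}|I_t(\bO)|\leq|F|^\varepsilon\prod_v\big(Ct^\delta\|b_v\|_{C^\theta}\big).
\]
\end{lemma}

\begin{proof}
Define $\varrho_i$ by $1/\varrho_i=1-i\varepsilon/3$, for $i=1,2,3$. Suppose first that all $b_v\equiv1$. For $\omega\in\Z$ and $t\in[0,1]$, we can write
\[
\int_0^te^{\imath\omega t'}dt'=\frac1{\jb\omega}\sum_{(e,j)\in\{0,1\}\times\Z}a_{e,j}(\omega)\,e^{\imath(e\omega+j)t},\qquad|a_{e,j}(\omega)|\leq a^*_{e,j},\quad\sum a^*_{e,j}<\infty .
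\]
For $\omega\neq0$, this is direct integration. For $\omega=0$, it is the Fourier series of $|t|$ on $[-\pi,\pi]$. Integrating from the leaves to the root gives
\[
|I_t(\bO)|\leq\sum_{(e_v,j_v)_v}\prod_v\frac{a^*_{e_v,j_v}}{\jb{\omega_v}},\qquad\omega_v=\Omega_v+\sum_{x\text{ inner child of }v}(e_x\omega_x+j_x).
\]
For given $(e_v,j_v)_v$, the map $\bO\mapsto(\omega_v)$ is a bijection of $\Z^{|\tau|}$. Hence $\|I_t\|_{\ell^{\varrho_1}}\leq C^{|\tau|}$.

In general, fix $\theta\in(\frac12-\frac\varepsilon3,\frac12)$, and extend each $b_v$ to a $2\pi$-periodic $C^\theta$ function. H\"older's inequality on dyadic blocks shows that its Fourier coefficients have $\ell^{\varrho_1}$ norm $\lesssim\|b_v\|_{C^\theta}$. Now $I_t$ is the convolution of the preceding sequence with the tensor product of these coefficients. By Young's inequality, $\|I_t\|_{\ell^{\varrho_2}}\leq\prod_v(C\|b_v\|_{C^\theta})$.

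We also have $\|I_t\|_{\ell^\infty}\leq\prod_v(t\|b_v\|_\infty)$. Interpolation gives $\|I_t\|_{\ell^{\varrho_3}}\leq\prod_v(Ct^\delta\|b_v\|_{C^\theta})$, with $\delta=1-\varrho_2/\varrho_3$. We conclude by H\"older's inequality on $F$.
\end{proof}

\section{Proof of Theorem \ref{thm:explicit}}\label{sec:explicit}

Since $\alpha>\frac d4$, we may assume that $s>-\alpha$. Let $u^{(n)}$ be the maximal solution of \eqref{eq:explicit} in $\ca$. It is adapted to the usual filtration of the data and the noise. Set $\fm_n(t):=\|u^{(n)}(t)\|_{L^2}^2-c_n(t)$. The generating function $e^{az+b\overline z-abc}$ of the Hermite polynomials gives
\[
\mathscr H_{q+1,q}(u^{(n)};c_n)=\sum_{j=0}^qj!\binom{q+1}j\binom qj\,\fm_n^j\,W_{q+1-j,q-j}(u^{(n)}).
\]
So $u^{(n)}$ solves \eqref{eq:approx}, with $\nu=2q$ and with coefficients that are polynomials in $\fm_n$. Theorem \ref{thm:main} applies to these random coefficients, because its exceptional set does not depend on $\lambda$.

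As $\lambda$ is real, the nonlinearity does not contribute to the mass. It\^o's formula gives
\[
d\fm_n=2\operatorname{Im}\sum_{\jb k\leq2^n}\overline{u_k^{(n)}}\,\sigma_k\,d\beta^{(k)}.
\]
Thus $\fm_{n+1}-\fm_n$ is a local martingale with bracket $\int Q_n(t)^2dt$, where
\[
Q_n\lesssim\|u^{(n+1)}-u^{(n)}\|_{H^s}+2^{-n(\alpha+s)}\|u^{(n+1)}\|_{H^s}.
\]
Its initial value is a Gaussian polynomial of degree two, of size $O(2^{-n(2\alpha-d/2)})$ in every $L^P$. Decrease $\delta$ so that $\delta\leq\alpha+s$; then also $\delta\leq2\alpha-\frac d2$. Put $Y_n(t):=\|\fm_{n+1}-\fm_n\|_{C^\theta([0,t])}$. Such norms are continuous in $t$ before explosion, since the $\fm_n$ are locally H\"older of every order below $\frac12$.

Fix an integer $K$. By Theorem \ref{thm:main}, there are deterministic $T_K\in(0,1]$ and $C_K$ with the following property. Suppose that $R\leq K$, that $t\leq T_K$, and that $\fm_n,\fm_{n+1}$ have $C^\theta$ norms at most $K$ on $[0,t)$. Then neither solution explodes at time $t$, and
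\begin{equation}\label{eq:Q}
Q_n(t)\leq C_K\big(2^{-\delta n}+Y_n(t)\big).
\end{equation}
Here we apply the theorem with the coefficients extended as constants after time $t$.

Let $\varsigma_n$ be the minimum of $T_K$, the two explosion times, and the infimum of the times at which $Y_n>1$ or \eqref{eq:Q} fails. This is a stopping time; its definition does not involve $R$. We have $Q_n\leq2C_K$ before $\varsigma_n$, so the martingale extends continuously to $\varsigma_n$. For $P$ with $\theta<\frac12-\frac2P$, the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion give
\[
\E\big[Y_n(t\wedge\varsigma_n)^P\big]\lesssim_K2^{-\delta nP}+\int_0^t\E\big[Y_n(t'\wedge\varsigma_n)^P\big]\,dt'.
\]
By Gronwall's lemma, $\E[Y_n(\varsigma_n)]\lesssim_K2^{-\delta n}$. Hence, almost surely, $\sum_nY_n(\varsigma_n)<\infty$ for every $K$.

Fix such a realization, and choose $K\geq R+3+\sup_n|\fm_n(0)|$. Choose $n_0$ with $\sum_{n\geq n_0}Y_n(\varsigma_n)<1$. Then choose $T\in(0,T_K)$ such that $u^{(1)},\dots,u^{(n_0)}$ exist on $[0,T]$ and $\|\fm_{n_0}\|_{C^\theta([0,T])}\leq K-2$.

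We show by induction on $n\geq n_0$ that $\varsigma_n\geq T$ and that $u^{(n+1)}$ exists on $[0,T]$. By telescoping, $\fm_n$ and $\fm_{n+1}$ have norms at most $K-1$ on $[0,\varsigma_n\wedge T)$. So there is no explosion at time $\varsigma_n\wedge T$. If we had $\varsigma_n<T$, then slightly beyond $\varsigma_n$ both norms would stay below $K$, and $Y_n$ would stay below $1$. Inequality \eqref{eq:Q} would then persist, contradicting the definition of $\varsigma_n$.

It follows that $\sum_nY_n(T)<\infty$. Parts $(ii)$ and $(iii)$ of Theorem \ref{thm:main} now give $\sum_n\|u^{(n+1)}-u^{(n)}\|_T<\infty$.\qed

\appendix

\section{Proof of Lemma \ref{lem:linear}}\label{app:linear}

\emph{A Fourier series for the noise.} We use a classical periodization. Let $\rho_0=0$ if $H\leq\frac12$, and $\rho_0=H\pi^{2H-2}$ otherwise. Let $f(t)=|t|^{2H}-\rho_0t^2$ on $[-\pi,\pi]$. For an integer $\xi\geq1$, integrations by parts give
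\[
f_\xi=-\frac{c_H}{\xi}\int_0^\pi t^{2H-1}\sin(\xi t)\,dt\quad(H\leq\tfrac12),\qquad f_\xi=-\frac{c_H}{\xi^3}\int_0^\pi t^{2H-3}\sin(\xi t)\,dt\quad(H>\tfrac12),
\]
with $c_H>0$. The powers of $t$ are nonincreasing, so $0\leq-f_\xi\lesssim\xi^{-1-2H}$. Setting $\rho_\xi=-\xi^2f_\xi/2$ for $\xi\neq0$, we obtain
\[
|t|^{2H}=\sum_{\xi\in\Z}\rho_\xi\Big|\int_0^te^{\imath\xi t'}dt'\Big|^2\quad(|t|\leq\pi),\qquad0\leq\rho_\xi=\rho_{-\xi}\lesssim\jb\xi^{1-2H}.
\]
On $[0,1]$, we may therefore realize $\beta^{(k)}_t$ as $\sum_\xi\sqrt{\rho_\xi}\,g_{k,\xi}\int_0^te^{\imath\xi t'}dt'$. In the complex case, the $g_{k,\xi}$ are independent standard complex Gaussian variables. In the real case, they are subject to $g_{k,-\xi}=\overline{g_{k,\xi}}$.

\smallskip
\emph{Definition of the variables.} Put $a_{k,\xi}:=-\sigma_k\sqrt{\rho_\xi}/(\xi-|k|^2)$ for $\xi\neq|k|^2$, and $a_{k,|k|^2}:=-\imath\sigma_k\sqrt{\rho_{|k|^2}}$. Then
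\[
(e^{\imath t\Delta}\Psi)_k=\sum_{\xi\neq|k|^2}a_{k,\xi}g_{k,\xi}e^{\imath(\xi-|k|^2)t}-\sum_{\xi\neq|k|^2}a_{k,\xi}g_{k,\xi}+t\,a_{k,|k|^2}g_{k,|k|^2}+\sigma'_kg_k .
\]
Let $\psi^\fl_k$ be the $\varkappa$-th term, restricted to $k\in A_N$ and $\xi\in A_\Lambda$. In the third term $\xi=|k|^2$, and the fourth is assigned to $\Lambda=2$. This defines the $X^\fl_{k,j}$, with $j=\xi-|k|^2$ for $\varkappa=1$ and $j=0$ otherwise. Properties $(a)$ and $(b)$ follow.

\smallskip
\emph{Covariances.} With $j=\xi-|k|^2$, Peetre's inequality and \eqref{eq:weights} give
\[
|a_{k,\xi}|^2\lesssim\jb k^{-2\alpha}\jb j^{-2+|2H-1|}.
\]
Moreover, $\Lambda\lesssim\jb jN^2$ for $k\in A_N$ and $\xi\in A_\Lambda$. Since $|2H-1|<1$, the first sum in $(c)$ is $\lesssim N^{-2\alpha}(N^2/\Lambda)^{4\epsilon}$ for small $\epsilon$.

The second sum vanishes in the complex case. In the real case $d=1$, and it is bounded by a constant times
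\begin{align*}
\sum_{k\in A_N}\sum_{\xi\in A_\Lambda}|a_{k,\xi}a_{k,-\xi}|&\lesssim\sum_{k\in A_N}\sum_{\xi\in A_\Lambda}\frac{N^{4H-2-2\alpha}\Lambda^{1-2H}}{\jb{\xi-k^2}\jb{\xi+k^2}}\\
&\lesssim N^{-1-2\alpha}\min(1,N^2/\Lambda)^{2H}\log\Lambda .
\end{align*}
Here we used that $\sum_{\xi\in A_\Lambda}\jb{\xi-k^2}^{-1}\jb{\xi+k^2}^{-1}$ is $O(\Lambda N^{-4})$ when $\Lambda\ll N^2$, and $O(\Lambda^{-1}\log\Lambda)$ otherwise. The result is again $\lesssim N^{-2\alpha}(N^2/\Lambda)^{4\epsilon}$ if $4\epsilon\leq H$. Taking also $6\epsilon\leq\alpha-\gamma$ proves $(c)$.

Finally, by $(c)$, the trigonometric polynomial $\sum_jX^\fl_{k,j}e^{\imath jt}$ has pointwise variance $\lesssim N^{-2\gamma}2^{-4\epsilon h}$. Its degree is at most $4^h$, so its supremum is at most $C4^{h/P}$ times its $L^P$ norm in time. Gaussian moment bounds with $P\geq2/\epsilon$ give $(d)$.\qed

\begin{thebibliography}{99}

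\bibitem{BOP} \'A. B\'enyi, T. Oh and O. Pocovnicu, Higher order expansions for the probabilistic local Cauchy theory of the cubic nonlinear Schr\"odinger equation on $\R^3$. \emph{Trans. Amer. Math. Soc. Ser. B} 6 (2019).

\bibitem{Bo} J. Bourgain, Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 176 (1996).

\bibitem{Br} R. P. Brent, The parallel evaluation of general arithmetic expressions. \emph{J. ACM} 21 (1974).

\bibitem{Ch} M. Christ, Power series solution of a nonlinear Schr\"odinger equation. In \emph{Mathematical aspects of nonlinear dispersive equations}, Ann. of Math. Stud. 163 (2007).

\bibitem{DPD} G. Da Prato and A. Debussche, Two-dimensional Navier--Stokes equations driven by a space-time white noise. \emph{J. Funct. Anal.} 196 (2002).

\bibitem{DH} Y. Deng and Z. Hani, On the derivation of the wave kinetic equation for NLS. \emph{Forum Math. Pi} 9 (2021).

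\bibitem{DH2} Y. Deng and Z. Hani, Full derivation of the wave kinetic equation. \emph{Invent. Math.} 233 (2023).

\bibitem{DNY} Y. Deng, A. R. Nahmod and H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations. \emph{Invent. Math.} 228 (2022).

\bibitem{De} A. Deya, On the 1d stochastic Schr\"odinger product. arXiv:2310.20281.

\bibitem{De2} A. Deya, Cubic NLS on the circle with white-noise initial data: a strong solution. arXiv:2612.12903.

\bibitem{DFT} A. Deya, R. Fukuizumi and L. Thomann, Renormalization of a 1d quadratic Schr\"odinger model with additive noise. arXiv:2304.03114.

\bibitem{FOW} J. Forlano, T. Oh and Y. Wang, Stochastic nonlinear Schr\"odinger equation with almost space-time white noise. \emph{J. Aust. Math. Soc.} 109 (2020).

\bibitem{Liu} R. Liu, On the probabilistic well-posedness of the two-dimensional periodic nonlinear Schr\"odinger equation with the quadratic nonlinearity $|u|^2$. arXiv:2205.07797.

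\bibitem{RBG} L. R\'onyai, L. Babai and M. K. Ganapathy, On the number of zero-patterns of a sequence of polynomials. \emph{J. Amer. Math. Soc.} 14 (2001).

\end{thebibliography}

\end{document}
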